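\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\calD}{\mathcal D}
\newcommand{\calN}{\mathcal N}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calV}{\mathcal V}
\newcommand{\abar}{{\underline a}}

\begin{document}

\title[Collapse of unstable hard stars]{On the collapse of unstable steady states to black holes for the free boundary hard phase model in general relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hao and Miao proved that static balls of hard phase fluid with large central density are nonlinearly unstable. We show that this instability leads to a black hole. Consider any sufficiently small spherically symmetric perturbation in a direction whose component along the fastest growing mode is compressive, for instance an inward velocity with arbitrary profile. We prove that the solution stays smooth, and its pressure stays positive, while the surface of the star crosses its Schwarzschild radius and shrinks to radius zero in finite proper time. The spacetime has a complete future null infinity and a regular event horizon, and the whole star falls into the black hole. The proof combines an estimate for the departure from equilibrium, uniform in the central density, with a system of pointwise inequalities which is preserved by the full nonlinear flow.
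\end{abstract}

\section{Introduction}

\subsection{General setup}
We study the Einstein--Euler system for an isolated ball of perfect fluid with the hard phase equation of state $p=\rho-\rho_0$. We fix the unit of length by $4\pi\rho_0=1$ and define the enthalpy $\sigma>0$ by
\[
8\pi\rho=\sigma^2+1,\qquad 8\pi p=\sigma^2-1 .
\]
All solutions in this paper are spherically symmetric. The flow is then irrotational, its unit velocity is $-\sigma^{-1}\nabla\phi$ for a potential $\phi$, and in the fluid the equations are (see \cite{Ch95,FS})
\begin{equation}\label{EE}
\mathrm{Ric}(g)=2\,d\phi\otimes d\phi+g,\qquad \Box_g\phi=0,\qquad \sigma^2=-g(\nabla\phi,\nabla\phi).
\end{equation}
The surface of the ball is a free boundary, on which
\begin{equation}\label{BC}
\sigma=1\quad\text{and}\quad \nabla\phi\ \text{is tangent to the surface}.
\end{equation}
The Hawking mass $m$ takes a constant value $M$ on the surface, and the exterior is a part of the Schwarzschild spacetime of mass $M$. The model is physical only where $\sigma\ge1$. In the two-phase model of Christodoulou \cite{Ch95}, a phase transition takes place when this inequality is about to fail.

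For each central redshift $\kappa>0$ there is one steady state with $\sigma=e^{\kappa}$ at the center \cite{HM}. We write $R_\kappa$ and $M_\kappa$ for its radius and mass. To describe nearby solutions we use the future light cones $C_u$ with vertex at the center, where $u$ is $e^\kappa$ times the proper time of the vertex. We denote by $r$ the area radius, by $R(u)$ its value where $C_u$ meets the surface, and we put $\mu=2m/r$. In our solutions $r$ always decreases along ingoing light rays, so a sphere is trapped exactly when $\mu>1$.

\subsection{Statement of the main result}
A \emph{perturbation} of a steady state is a family $\calS_\delta$ of smooth solutions of \eqref{EE}--\eqref{BC}, defined on some interval $0\le u\le\bar u$ with $\bar u>0$ and depending smoothly on a small parameter $\delta$, such that $\calS_0$ is the steady state. For large $\kappa$ we show in Section \ref{sec4} that the linearized solution satisfies
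\begin{equation}\label{ell}
\partial_\delta\mu|_{\delta=0}=\ell\,e^{\lambda u}\mu_*(r)+o(e^{\lambda u})\qquad\text{as }u\to\infty .
\end{equation}
Here $\lambda>0$ is the largest growth rate, $\mu_*>0$ is a normalized profile, and $\ell$ is a linear functional of the linearized data, given by \eqref{ellformula}. Thus $\ell>0$ says that the fastest mode moves mass inward. If $\ell\ne0$, this holds for exactly one of the two families $\calS_{\pm\delta}$.

\begin{theorem}\label{main}
There are constants $\kappa_0$ and $C$ with the following property. Let $\kappa\ge\kappa_0$, and let $\calS_\delta$ be a perturbation of the steady state with $\ell>0$. For every sufficiently small $\delta>0$ there are $u_1<u_H<u_*<\infty$ such that $\calS_\delta$ extends to a smooth solution on $0\le u<u_*$, and:
\begin{enumerate}
\item The fluid remains in the hard phase. The pressure is positive in the interior, and its outward normal derivative on the surface is negative.
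\item The radius $R(u)$ is strictly decreasing on $[u_1,u_*)$, with
\[
R(u_H)=2M,\qquad \lim_{u\to u_*}R(u)=0 .
\]
The surface reaches $r=0$ in finite proper time. There is no trapped sphere for $u\le u_H$, and every cone $C_u$ with $u_H<u<u_*$ contains trapped spheres.
\item Future null infinity is complete, and $C_{u_H}$ is the event horizon of a black hole of mass $M$.
\item Each of $u_1,u_H,u_*$ differs from $\lambda^{-1}\log\frac1{\delta\ell}$ by at most $C$.
\end{enumerate}
\end{theorem}

The simplest perturbations covered by the theorem are the following.

\begin{corollary}\label{kick}
Let $\kappa\ge\kappa_0$, and let $\chi\in C_c^\infty((0,R_\kappa))$ be nonnegative and not identically zero. On the slice $t=0$ of Schwarzschild coordinates, keep the mass function of the steady state, and prescribe the radial three-velocity $\mathsf v$ and the enthalpy by
\[
\mathsf v=-\delta\chi(r),\qquad \sigma^2=\sigma_\kappa^2\,\frac{1-\mathsf v^2}{1+\mathsf v^2}.
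\]
These data satisfy the constraints, have mass $M_\kappa$, and tend to the static data in $C^\infty$ as $\delta\to0$. For every sufficiently small $\delta>0$, their evolution collapses to a black hole as in Theorem \ref{main}.
\end{corollary}

\begin{remark}
The region $u<u_*$ contains the whole exterior of the black hole and the whole causal past of the surface. We do not describe the rest of the black hole interior. We also make no claim about the sign $\ell<0$, or about unstable steady states with $\kappa<\kappa_0$.
\end{remark}

\subsection{History and related works}
Oppenheimer and Snyder \cite{OS} described the collapse of a ball of dust, a model which has no equilibrium. Once pressure is present there are static stars, and collapse is expected to start from their instability. This scenario goes back to Chandrasekhar \cite{Cha}, to Harrison, Thorne, Wakano and Wheeler \cite{HTWW}, and to Meltzer and Thorne \cite{MT}. It has been observed in many simulations, for example \cite{NC,RRK}.

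The linear part of the scenario is well understood. Had\v zi\'c, Lin and Rein \cite{HLR} found growing modes for gaseous stars of large central redshift, and Had\v zi\'c and Lin \cite{HL} proved the turning point principle. The expectation that some of the nearby solutions collapse is recorded in the introduction of \cite{HLR}. For the hard phase, Fournodavlos and Schlue \cite{FS} studied small stars. Hao and Miao \cite{HM}, whose paper is our starting point, proved linear stability for small $\kappa$ and both linear and nonlinear instability for large $\kappa$. Hao and Xu \cite{HX} recently extended the linear theory to general liquid stars and proved a turning point principle for them. The nonlinear theorem of \cite{HM} follows a solution until it leaves a small neighborhood of the steady state, and does not say what happens afterwards.

Formation of trapped surfaces in spherical symmetry is known for scalar fields \cite{Ch91}, for Vlasov matter \cite{AR}, and for fluids in a class of weak solutions \cite{BL}. These theorems start from data which are prepared to focus, not from small smooth perturbations of an equilibrium. Moschidis \cite{Mo} produced black holes from small perturbations of anti-de Sitter space, by a mechanism which relies on reflection at infinity. To our knowledge, Theorem \ref{main} is the first proof that arbitrarily small smooth perturbations of a regular, asymptotically flat static star form a black hole.

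We borrow several things from earlier work. The null variables $\theta,\zeta,\alpha$ below, and the use of a transport equation for $\alpha$ at the center, come from Christodoulou's papers on the scalar field \cite{Ch86,Ch93}. The use of a planar system to describe steady states with large $\kappa$ follows \cite{HLR,HM}. The explicit singular steady state is due to Tolman \cite{To} and to Buchdahl and Land \cite{BuL}. For the massless scalar field, exact self-similar solutions and black hole perturbations of the analogous singular state were studied by Roberts \cite{Ro} and Hayward \cite{Ha}, and they guided our choice of barriers. Bounding a nonlinear error by a faster exponential than the leading mode is a standard device in instability proofs; see \cite{GHS}.

\subsection{Main ideas for the proof}
\subsubsection{Departure from equilibrium}
As $\kappa\to\infty$, the steady state converges to the explicit singular solution outside a core of radius $e^{-\kappa}$. The core is not explicit, and we want to keep it in the linear regime. The key is the spectral bound $\lambda^2\le3.8<4$. It implies that along an outgoing light cone the fastest mode \emph{increases} like a power of $r$. So when the perturbation has reached a fixed small size at the surface, it is still negligible in the core on the same cone. We justify this for the nonlinear problem, with constants independent of $\kappa$, by constructing a supersolution of a transport equation along ingoing rays.

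\subsubsection{Collapse}
From then on the perturbation is large in the outer part of the star. There we use the quantity
\[
\Gamma=\mu-\tfrac13r^2-r^2\sigma^2,
\]
which vanishes on the singular steady state. Together with its ingoing derivative it satisfies a pair of transport equations which preserve positivity. Reflection at a free boundary would normally destroy such a sign. But on the surface $\Gamma=2M/R-4R^2/3$, and this is positive as soon as the star has contracted. Starting from $\Gamma>0$, further barriers show that the fluid keeps moving inward and that the pressure increases along every ingoing ray. They control the solution until $R=0$, which takes a bounded amount of time $u$. In this time no signal from the outer part can reach the core.

\subsection{Outline of the paper}
Section \ref{sec2} contains the equations in null form and the local theory. Section \ref{sec3} describes the steady states for large $\kappa$, and Section \ref{sec4} their fastest mode. Section \ref{sec5} proves the uniform nonlinear estimate. In Section \ref{sec6} we establish a collapse criterion for large solutions, and deduce Theorem \ref{main} and Corollary \ref{kick}.

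\section{Null formulation}\label{sec2}
Write $g=-\Omega^2du\,dv+r^2g_{S^2}$, so that $1-\mu=-4\Omega^{-2}r_ur_v$ and $\sigma^2=4\Omega^{-2}\phi_u\phi_v$. We work with $r_u<0$ and $\phi_u,\phi_v>0$. The system \eqref{EE} becomes
\begin{equation}\label{dn}
\begin{gathered}
rr_{uv}+r_ur_v=-\tfrac14\Omega^2(1-r^2),\qquad r\phi_{uv}+r_u\phi_v+r_v\phi_u=0,\\
(\Omega^{-2}r_u)_u=-r\Omega^{-2}\phi_u^2,\qquad (\Omega^{-2}r_v)_v=-r\Omega^{-2}\phi_v^2 .
\end{gathered}
\end{equation}
Where $\mu<1$ we use the null vectors $E_+=(r/r_v)\partial_v$ and $E_-=-(r/r_u)\partial_u$. In the coordinates $(u,r)$ they are $E_+=r\partial_r$ and $E_-=a\partial_u-r\partial_r$, where $a=E_-u$. \emph{A prime always denotes $E_+$.} Our normalization of $u$ means that $a/r\to2e^\kappa$ at the center. Set
\begin{gather*}
\theta=E_+\phi,\qquad \zeta=E_-\phi,\qquad d=\theta/\zeta,\qquad \alpha=\theta+E_+\theta,\qquad\beta=\zeta-E_-\zeta,\\
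K=-\log(1-\mu),\qquad h=\frac{\mu-r^2}{1-\mu},\qquad q=\frac{r^2}{1-\mu},\qquad \Sigma=r^2\sigma^2=(1-\mu)\theta\zeta,\\
\Gamma=\mu-\tfrac13r^2-\Sigma,\qquad G=\beta/\zeta-\zeta^2 .
\end{gather*}
Smoothness at the center means that $\theta/r>0$ and $\mu/r^2$ are smooth in $(u,r)$ up to $r=0$. There $\theta/r=\zeta/r=\sigma$ and $\alpha/r=\beta/r=2\sigma$.

\begin{lemma}
Let $F(\alpha,\theta,K,r)=(2h-1)\alpha+\theta\big[(1+h)\theta^2-3h-2q\big]$. Then
\begin{gather}
E_-\theta=h\theta-\zeta,\quad \zeta'=\theta-h\zeta,\quad K'=\theta^2-h,\quad E_-K=h-\zeta^2,\quad a'=(1-h)a,\label{first}\\
E_-\alpha=F(\alpha,\theta,K,r),\qquad \beta'=-F(\beta,\zeta,K,r),\label{second}\\
(\log\sigma^2)'=\alpha/\theta-\theta^2+d-3,\qquad E_-\log\sigma^2=3-G-1/d,\label{sigma}\\
E_-\Gamma=\Gamma+\Sigma G,\qquad G'+(h+d-1)G=3h+2q-3\theta\zeta=\frac{3\Gamma}{1-\mu}.\label{GG}
\end{gather}
On the surface, $r\mu=2M$ is constant and
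\begin{equation}\label{bdry}
\theta\zeta=q,\qquad \alpha=d^2\beta+(\theta-\zeta)(\theta^2-4d).
\end{equation}
\end{lemma}

\begin{proof}
The first equation of \eqref{dn} is $rr_{uv}=hr_ur_v$. With the other three it gives \eqref{first} and
\[
[E_-,E_+]=(h-1)(E_++E_-).
\]
Since $1+h=(1-r^2)e^K$, we have $h'=(1+h)(\theta^2-h)-2q$ and $E_-h=(1+h)(h-\zeta^2)+2q$. Hence
\[
E_-\alpha=(h\theta-\zeta)'+(h-1)\theta'+h(h\theta-\zeta)=(2h-1)\alpha+\theta(h'+h^2-2h)=F .
\]
The equation for $\beta$ follows from the symmetry $(E_+,E_-,\theta,\zeta)\mapsto(-E_-,-E_+,\zeta,\theta)$ of these relations. Differentiating $\sigma^2=\theta\zeta/q$ gives \eqref{sigma}. In particular $E_-\Sigma=\Sigma(1-G-1/d)$. Together with $E_-\mu=\mu-r^2-\Sigma/d$, this gives the equation for $\Gamma$. The equation for $G$ follows from those for $\beta'$ and $\zeta'$.

The fluid velocity is parallel to $\theta E_-+\zeta E_+$. This vector applied to $r\mu$ gives $r(\theta-\zeta)(\Sigma-r^2)$, which vanishes on the surface. Applied to $\log\sigma^2$ it must give zero on the surface, and this is the second identity of \eqref{bdry}.
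\end{proof}

To pass through $\mu=1$, where $\theta$ is infinite, we use
\[
L=\phi_v^{-1}\partial_v=bE_+,\qquad \eta=\Sigma/\zeta=(1-\mu)\theta,\qquad b=1/\theta=(1-\mu)/\eta .
\]
In double null coordinates $E_-=a\partial_u$ and $L=\abar\,\partial_v$, where $\abar=1/\phi_v$, and
\begin{equation}\label{reg}
\begin{gathered}
Lr=br,\quad L\mu=\eta-(\mu-r^2)b,\quad L\zeta=1-\frac{(\mu-r^2)\zeta}{\eta},\quad La=\Big(b-\frac{\mu-r^2}{\eta}\Big)a,\\
E_-\eta=\eta\zeta^2-(1-\mu)\zeta,\qquad E_-\abar=(b\zeta-1)\abar .
\end{gathered}
\end{equation}
The vector $U=E_-+\zeta L$ is tangent to the surface. The equations for $E_-\Gamma$ and $E_-\log\sigma^2$, with $1/d=b\zeta$, hold for all values of $\mu$. So does the equation for $G$ after multiplication by $b$.

Local existence for the free boundary problem is known \cite{KE,Ch96,MS}. We record the form we need, which requires no sign of the pressure.

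\begin{proposition}\label{local}
A smooth solution on $0\le u\le\bar u$ has a unique maximal extension to an interval $0\le u<u_*$. On compact subintervals it depends smoothly on parameters. The part of the solution inside an ingoing light ray is determined by its own data, and can be evolved by itself. The solution, or such a part of it, extends past a finite value of $u$ if up to that value:
\begin{enumerate}
\item on a fixed neighborhood of the center, $\alpha/r$, $r/\theta$ and $K$ are bounded;
\item elsewhere, $\mu$ is bounded and $r,\zeta,\eta,a$ stay in a compact subset of $(0,\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Split the fluid along an ingoing ray near the center. Inside the ray we argue as in \cite{Ch86}. The function $f=\alpha/r$ determines $\theta/r=\int_0^1xf(xr)\,dx$. It then determines $K/r^2$, $\zeta/r$ and $a/r$ by integration of \eqref{first} from the center, with no loss of derivatives. By \eqref{second},
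\[
\partial_uf-\frac ra\,\partial_rf=\frac{2h\alpha+\theta[(1+h)\theta^2-3h-2q]}{ar}.
\]
The coefficients are regular at $r=0$, and no characteristic enters the domain through its sides. Iteration along characteristics gives existence, uniqueness and smooth dependence. The differentiated equations are linear in the highest derivatives, so regularity persists under (1).

Outside the ray, choose $v$ so that the surface is $\{v=u\}$. Then \eqref{reg} is a diagonal semilinear hyperbolic system in one space dimension, on a fixed domain. The boundary conditions $\eta=r^2/\zeta$ and $\abar=a/\zeta$ give the incoming unknowns in terms of the outgoing ones. The classical theory of such systems applies as long as the unknowns stay in a compact set. This is the case under (2), because the equation for $\abar$ is linear. Finally, the defects in the two constraints $E_-r=-r$ and $E_-\mu=\mu-r^2-(1-\mu)\zeta^2$ satisfy a homogeneous linear system along $L$, so they vanish.
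\end{proof}

\section{Steady states}\label{sec3}
For a steady state, $\theta=\zeta$, $\theta'=(1-h)\theta$, $\alpha=\beta=(2-h)\theta$, $a=2\theta$ and $(\log\sigma^2)'=-h-\theta^2$. With $\mu_\infty=\frac12+\frac13r^2$, the static equations can be written as
\begin{equation}\label{static}
(\mu-\mu_\infty)'=(\Sigma-\tfrac12)-(\mu-\mu_\infty),\qquad
\Sigma'=-\theta^2\big[3(\mu-\mu_\infty)+(\Sigma-\tfrac12)\big].
\end{equation}
The \emph{singular steady state} is the solution $\mu=\mu_\infty$, $\Sigma=\frac12$. Its radius is $R_\infty=1/\sqrt2$ and its mass is $M_\infty=R_\infty/3$. Put
\[
z(r)=\frac{3}{3-2r^2},\qquad\text{so that}\quad z'=2z(z-1),\quad 1\le z\le\tfrac32\ \text{ on }[0,R_\infty].
\]
On the singular steady state,
\begin{equation}\label{sing}
\theta^2=z,\quad h=2-z,\quad q=3(z-1),\quad 1-\mu=\frac1{2z},\quad \beta=\theta^3,\quad \Gamma=G=0 .
\end{equation}
We continue the regular steady states beyond their surfaces by \eqref{static}. We write $r_c=e^{-\kappa}$ and $\hat r=r/r_c$.

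\begin{lemma}\label{steady}
\begin{enumerate}
\item As $\kappa\to\infty$, the functions $\theta/\hat r$, $h/\hat r^2$ and $q/\hat r^2$ converge smoothly, as functions of $\hat r^2$, on bounded sets. The limit satisfies $q=0$ and, for $\hat r>0$,
\begin{equation}\label{core}
\theta^2\le\tfrac32,\qquad 0<h\le\min\{\tfrac43,\tfrac32\theta^2\},\qquad \lim_{\hat r\to\infty}(\theta,h)=(1,1).
\end{equation}
\item For large $\kappa$ and $r_c\le r\le1$, we have $|\mu-\mu_\infty|+|\Sigma-\frac12|\le C(r_c/r)^{1/2}$. In particular $R_\kappa\to R_\infty$ and $M_\kappa\to M_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the variable $\hat r$, the regular solution has $\theta/\hat r\to1$ at the center and depends smoothly on the parameter $r_c^2$. For $r_c=0$, the function $X=\theta^2$ satisfies
\[
X'=2X(1-h),\qquad h'=(1+h)(X-h),\qquad X\sim3h\sim\hat r^2\ \text{ as }\hat r\to0 .
\]
Clearly $h$ stays positive. The function $\Phi=3h-\frac32h^2-X$ vanishes at the center and satisfies
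\[
\Phi'+(1-h)(1+3h)\Phi=\tfrac92h^2(1-h)^2 .
\]
Hence $\Phi\ge0$. This gives $X\le\frac32$ and $h'\le h(1+h)(2-\frac32h)$, so $h\le\frac43$. At a zero of $\frac32X-h$, its derivative is $\frac12X(7-5h)>0$, so $h\le\frac32X$. Finally,
\[
\big(X-\log X+2h-4\log(1+h)\big)'=-2(h-1)^2,
\]
and LaSalle's principle gives $(X,h)\to(1,1)$. This proves (1).

Let $H=3(\mu-\mu_\infty)^2+(\Sigma-\frac12)^2$. By \eqref{static}, $H'\le(-2+C|\theta^2-1|)H$. Thus $H'\le-H$ as long as $H$ and $r$ are below a fixed small constant. By (1), $H$ is that small at a fixed large multiple of $r_c$. This proves (2) up to a fixed radius, and Gronwall's inequality extends it to $r=1$. The surface is the point where $\Sigma=r^2$.
\end{proof}

On a steady state the partial derivatives of $F$ are
\[
F_\theta=3(1+h)\theta^2-3h-2q,\qquad F_K=\theta\big[(1+h)(1-2h+\theta^2)-2q\big].
\]

\begin{corollary}\label{coeff}
There is $c>0$ such that, if $A$ is large and then $\kappa$ is large,
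\begin{equation}\label{coeffcore}
2h+\tfrac12|F_\theta|+\tfrac13\theta|F_K|\le6.6\,\theta\qquad\text{for }r\le Ar_c,
\end{equation}
while for $Ar_c\le r\le R_\kappa+c$,
\begin{equation}\label{coeffout}
\theta\ge0.99,\qquad 0.49\le h\le1.01,\qquad \theta^2(1+h)\le2.28,\qquad |F_\theta|+\theta|F_K|\le3.4 .
\end{equation}
Moreover $\theta\le1.23$ and $0\le h\le1.34$ in the whole star.
\end{corollary}

\begin{proof}
Under \eqref{core} we have
\[
2h\le2\sqrt2\,\theta,\qquad |F_\theta|=3|\theta^2+h(\theta^2-1)|\le\tfrac{13}3\theta^2,\qquad |(1+h)(1-2h+\theta^2)|\le2.6 .
\]
The left side of \eqref{coeffcore} is then at most $2.83\,\theta+3.04\,\theta^2<6.56\,\theta$. On the singular steady state, $F_\theta=3-3(z-1)^2$ and $F_K=-3(z-1)^2\theta$. So $|F_\theta|+\theta|F_K|=3+3(z-1)^3\le\frac{27}8$, and $\theta^2(1+h)=z(3-z)\le\frac94$. Now apply Lemma \ref{steady}.
\end{proof}

\section{Linearized equation}\label{sec4}
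In this section $\theta$ and $h$ belong to the steady state, and a dot denotes $\partial_\delta|_{\delta=0}$ at fixed $(u,r)$. By Proposition \ref{local} the dotted quantities exist for all $u\ge0$. Set
\[
y=\int_0^r\theta\,\frac{dr}r,\qquad Y=y(R_\kappa),\qquad t=u+y .
\]
On the steady state, $E_\pm=\theta(\partial_t\pm\partial_y)$ and $\partial_y\theta=1-h$.

\begin{proposition}
Define $W$ by $\dot K=2\theta W/r$. Then
\begin{equation}\label{lin}
r\dot\theta=W+E_+W,\qquad r\dot\zeta=W-E_-W,\qquad r\dot\alpha=E_+^2W+E_+W,\qquad r\dot\beta=E_-^2W-E_-W,
\end{equation}
and
\begin{equation}\label{wave}
W_{tt}=W_{yy}+\calV W,\qquad \calV=2(1+h)+\frac{h-2}{\theta^2}.
\end{equation}
At $y=Y$, the quantity $W_y+jW$ is independent of $t$, where $j=(2+h-\theta^2)/(2\theta)$ tends to $1/\sqrt6$ as $\kappa\to\infty$.
\end{proposition}

\begin{proof}
Linearizing \eqref{first} gives
\[
E_+\dot K=2\theta\dot\theta-(1+h)\dot K,\quad E_-\dot K=(1+h)\dot K-2\theta\dot\zeta,\quad E_-\dot\theta=h\dot\theta-\dot\zeta+\theta(1+h)\dot K .
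\]
Since $E_\pm(\theta/r)=\mp h\theta/r$, the first two equations give \eqref{lin}. The third then gives \eqref{wave}, because $E_-E_++(1-h)E_+=\theta^2(\partial_t^2-\partial_y^2)$. Let $\xi=\dot R/R_\kappa$. The surface conditions $\sigma=1$ and $r\mu=2M$ linearize to
\[
\frac2r\Big(W_y+\frac W\theta-\theta W\Big)=(h+\theta^2)\xi,\qquad (1-\mu)(\theta W+r\theta^2\xi)=\dot M .
\]
Eliminating $\xi$ shows that $W_y+jW$ is a constant multiple of $\dot M$.
\end{proof}

The function $\calV+2/y^2$ is smooth and even in $y$. So division by $y^2$ turns $\partial_y^2+\calV$ into the radial Laplacian on a ball in $\mathbb R^5$ plus a smooth potential. With the Robin condition $W_y+jW=0$, this operator has discrete spectrum. Its largest eigenvalue $\lambda^2$ is simple, with an eigenfunction $W_*>0$.

\begin{lemma}\label{spec}
As $\kappa\to\infty$, we have $3-o(1)\le\lambda^2\le3.8$.
\end{lemma}

\begin{proof}
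On the singular steady state $\calV=5-2z$. Hence $\calV$ is arbitrarily close to $3$ on arbitrarily long $y$-intervals when $\kappa$ is large. A slowly varying test function gives the lower bound.

For the upper bound, let $\psi_0=2(\theta-1)$. Expanding $\int(\partial_yW_*-\psi_0W_*)^2dy\ge0$ and integrating by parts, we find
\[
\lambda^2\int W_*^2\,dy\le\int(\calV+\partial_y\psi_0+\psi_0^2)W_*^2\,dy-(j+\psi_0(Y))W_*(Y)^2 .
\]
For large $\kappa$, both $j$ and $\psi_0(Y)$ are positive. By the last statement of Corollary \ref{coeff},
\[
\calV+\partial_y\psi_0+\psi_0^2=4-\frac{2-h-4\theta^2(\theta-1)^2}{\theta^2}\le4-\frac{0.66-0.33}{1.23^2}<3.8 .\qedhere
\]
\end{proof}

The function $W_t$ and all its $t$-derivatives solve \eqref{wave} with the homogeneous Robin condition. Expand them in eigenfunctions, use elliptic regularity on the five-dimensional ball, and integrate once in $t$. This gives, for some $\lambda_1\in(0,\lambda)$,
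\begin{equation}\label{ellformula}
W=\ell e^{\lambda t}W_*+O(e^{\lambda_1t}),\qquad
\ell=\frac{e^{-\lambda t}\int(\lambda W_t+W_{tt})W_*\,dy}{2\lambda^2\int W_*^2\,dy}.
\end{equation}
The expression for $\ell$ does not depend on $t$. The remainder bound holds after division by $y^2$ and with any number of derivatives. Its constants depend on $\kappa$ and on the perturbation.

Next we estimate the mode uniformly in $\kappa$. Put
\[
\psi=\partial_y\log W_*,\qquad \omega=e^{\lambda y}W_*/r\quad\text{for }r_c\le r\le R_\kappa .
\]
Normalize $W_*$ by $\omega(R_\kappa)=1$, and extend $\omega$ continuously by constants on both sides. Denote by $e^{\lambda u}K_*$, $e^{\lambda u}\theta_*$, and so on, the linearized quantities which belong to $W=e^{\lambda t}W_*$. Then \eqref{ell} holds with $\mu_*=(1-\mu)K_*$. On $[r_c,R_\kappa]$, \eqref{lin} gives
\begin{equation}\label{mode}
\begin{gathered}
K_*=2\theta\omega,\qquad\theta_*=(1+\theta(\lambda+\psi))\omega,\qquad\zeta_*=(1-\theta(\lambda-\psi))\omega,\\
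\beta_*=\big[\theta^2(2\lambda(\lambda-\psi)-\calV)-(2-h)\theta(\lambda-\psi)\big]\omega .
\end{gathered}
\end{equation}
Let $k=\sqrt{\max\{\lambda^2-3,0\}}$ and $s=\lambda-k-1$. By Lemma \ref{spec}, for large $\kappa$,
\[
1.7\le\lambda\le1.95,\qquad 0.05\le s\le0.74 .
\]

\begin{lemma}\label{omega}
If $A$ is large and then $\kappa$ is large, the following hold with $C$ independent of $\kappa$.
\begin{enumerate}
\item We have $|\omega'|\le C\omega$ everywhere, and $|\omega'/\omega-s|\le s/10$ on $[Ar_c,1/A]$. Consequently
\[
\omega\le C\max\{r,r_c\}^{1/25},\qquad \int_0^r\theta^2\omega\,\frac{dr}r\le C\theta^2\omega .
\]
\item We have $|\theta_*|+|\zeta_*|+|\alpha_*|+|\beta_*|+|K_*|/\theta\le C\theta\omega$, and $|\alpha_*'(R_\kappa)|\le C$.
\item For each fixed $r_0>0$, we have $-\frac32\le\psi\le0$ on $[r_0,R_\kappa]$ once $\kappa$ is large enough.
\end{enumerate}
\end{lemma}

\begin{proof}
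We use $\omega'/\omega=\theta(\lambda+\psi)-1$ and the Riccati equation
\[
\partial_y\psi=\lambda^2-\calV-\psi^2,\qquad \psi(Y)=-j\in(-\tfrac12,0).
\]
Suppose $\lambda^2-\calV\le k_1^2$ on an interval. Comparison with the hyperbolic cotangent gives $\psi\le k_1+1/l$ at distance $l$ from its left end, and $\psi\ge-k_1-1/l$ at distance $l$ from its right end. If the right end is $Y$, we also have $\psi\ge-\max\{k_1,j\}$, since $\psi$ decreases wherever it is below $-k_1$. As $\calV$ is bounded for $r\ge r_c/2$, this gives $|\psi|\le C$ for $r\ge r_c$. The first claim of (1) follows, and so does (2) for $r\ge r_c$. For $r\le r_c$, (2) follows from \eqref{lin}, Harnack's inequality and interior estimates for $W_*/y^2$. These are uniform in $\kappa$ by Lemma \ref{steady}(1).

Fix $e_0=1/400$. For a large $A_1$ we have $\calV\le3+e_0^2/100$ on $[A_1r_c,R_\kappa]$ and $\calV\ge3-e_0^2/100$ on $[A_1r_c,1/A_1]$. The comparison above gives $|\psi|\le k+e_0/2$ on $[Ar_c,1/A]$ if $A\gg A_1$. We claim that $|\psi+k|\le e_0$ there. This is clear if $k\le e_0/4$. Otherwise, on $[A_1r_c,R_\kappa]$, we have $\partial_y\psi\ge e_0^2/20$ whenever $\min\{e_0-k,0\}\le\psi\le0$. If $\psi>e_0-k$ at a point of $[Ar_c,1/A]$ and $A$ is large, then $\psi$ becomes positive before the surface and stays positive. This contradicts $\psi(Y)<0$. The claim proves (1), since $\theta$ is close to $1$ on this interval.

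For (3), on $[r_0,R_\kappa]$ we have $\lambda^2-\calV=\lambda^2-5+2z+o(1)\in(0,2)$. Thus $\partial_y\psi>0$ where $\psi=0$, and $\partial_y\psi<0$ where $\psi=-\frac32$. So $[-\frac32,0]$ is invariant when we integrate backward from $Y$.
\end{proof}

\section{Nonlinear a priori estimate}\label{sec5}
Let $\calS_\delta$ be a perturbation with $\ell>0$, let $\delta>0$, and set
\[
\tau=\delta\ell e^{\lambda u},\qquad \gamma=\frac{10}{3\lambda}\in\big[1.7,\,2-\tfrac1{30}\big].
\]
Extend $\dot\alpha$ beyond $R_\kappa$ by its first order Taylor polynomial in $r$. Extend $\dot\theta,\dot K,\dot\zeta,\dot\beta$ by their linearized equations along $E_+$. For $X\in\{\alpha,\theta,K,\zeta,\beta\}$ define the error
\[
\tilde X=X-X_\kappa-\delta\dot X,
\]
where $X_\kappa(r)$ is the static value. In this section all coefficients $\theta,h,F_\theta,F_K$ are static. From now on, constants $C$ depend neither on $\kappa$ nor on the perturbation.

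\begin{proposition}\label{apriori}
There are $\varrho_0>0$ and $C$ with the following property. For large $\kappa$ and each perturbation with $\ell>0$, there is $u_0$ such that the following holds for all small $\delta>0$. Let $\calR$ be the fluid region $\{u_0\le u\le u_1\}$, possibly together with the part of $\{u_1\le u\le u_2\}$ inside an ingoing ray issuing from $C_{u_1}$. Suppose that the solution exists on $\calR$, that $\tau(u_1)\le\varrho_0$, and that
\begin{equation}\label{small}
(\tau+\tau^{1/30})\,\omega^{1/4}\le\varrho_0\qquad\text{on }\calR .
\end{equation}
Then $|R-R_\kappa|\le C\tau$ for $u_0\le u\le u_1$, and on $\calR$
\begin{equation}\label{error}
|\tilde\alpha|+|\tilde\theta|+|\tilde\zeta|+|\tilde\beta|+|\tilde K|/\theta\le C\theta\,\tau^\gamma\omega^{5/4},\qquad |a-2\theta|\le C\theta^3\tau\omega .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: the weight.} We fix a large $A$, and afterwards choose $\varrho_0$ small. Let $n(r)$ be a smooth function with
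\[
n=2\ \text{ for }r\le Ar_c,\qquad n=1+\tfrac32s\ \text{ for }eAr_c\le r\le e^{-3}/A,\qquad n=4\ \text{ for }r\ge1/A,
\]
which is monotone on the two remaining intervals and has $|n'|\le1$. Then $1.07\le n\le4$. Define $w$ by $w'=(n-1)w$ and $w(R_\kappa)=1$, and put $N=\tau^\gamma w$. Near the center $w$ is proportional to $r$. So Lemma \ref{omega}(1) gives
\[
C^{-1}\theta\omega^{7/4}\le w\le C\theta\omega^{5/4}.
\]
Both $2-\gamma$ and $\gamma-1$ lie in $[\frac1{30},1]$. Hence \eqref{small} implies
\begin{equation}\label{sandwich}
\theta(\tau\omega)^2\le C\varrho_0N,\qquad N\le C\varrho_0\,\theta\tau\omega,\qquad\tau\omega\le C\varrho_0 .
\end{equation}

\textbf{Step 2: the error equations.} By \eqref{ellformula} and Lemma \ref{omega}(2), we can choose $u_0$ so that for $u\ge u_0$
\[
\delta\big(|\dot\alpha|+|\partial_u\dot\alpha|+|\dot\theta|+|\dot\zeta|+|\dot\beta|+|\dot K|/\theta\big)\le C\theta\tau\omega,
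\]
and $\delta(|\dot\alpha'|+|\partial_u\dot\alpha'|)\le C\tau$ at $R_\kappa$. We make the bootstrap assumptions
\begin{equation}\label{boot}
|\tilde\alpha|\le nN,\qquad |\tilde K|/\theta+|\tilde\zeta|+|\tilde\beta|\le\theta\tau\omega .
\end{equation}
After division by $\theta$, all these quantities are continuous up to the center. At $u=u_0$ the assumptions hold strictly for small $\delta$, since the errors are $O(\delta^2)$ there and $\gamma<2$.

From $\tilde\theta'+\tilde\theta=\tilde\alpha$ and $N'+N=nN$ we get $|\tilde\theta|\le N$. It follows that $\sigma^2=\sigma_\kappa^2(1+O(\tau\omega))$. Since $(\log\sigma_\kappa^2)'$ is close to $-2$ near $R_\kappa$, continuity of $R$ gives $|R-R_\kappa|\le C\tau$. So the extended linear solution satisfies the linearized transport equation and boundary condition up to errors of size $O(\tau^2)$. Integrating $a'=(1-h)a$ from the center and using Lemma \ref{omega}(1) gives the bound for $a$ in \eqref{error}. We now expand \eqref{first} and \eqref{second} and use \eqref{sandwich}:
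\begin{align}
\tilde K'+(1+h)\tilde K&=2\theta\tilde\theta+O(\varrho_0\theta N),\label{eK}\\
\tilde\zeta'+h\tilde\zeta&=\tilde\theta-\theta(1+h)\tilde K+O(\varrho_0\theta^2N),\label{ez}\\
\tilde\beta'+(2h-1)\tilde\beta&=-F_\theta\tilde\zeta-F_K\tilde K+O(\varrho_0\theta^2N),\label{eb}\\
E_-\tilde\alpha-(2h-1)\tilde\alpha&=F_\theta\tilde\theta+F_K\tilde K+O(\varrho_0\theta^2N).\label{ea}
\end{align}
In \eqref{ea}, $E_-$ is the vector field of the nonlinear solution. No derivative is lost, because the change of speed only contributes the term $(a-2\theta)\delta\,\partial_u\dot\alpha$.

\textbf{Step 3: integration along outgoing rays.} Let $p_0=|\tilde K|/(\theta N)$, $p_1=|\tilde\zeta|/N$ and $p_2=|\tilde\beta|/N$. By \eqref{eK}, $p_0'\le-(n+1)p_0+2+C\varrho_0$. Thus
\begin{equation}\label{p0}
p_0\le\tfrac23+C\varrho_0\ \text{ for }r\le Ar_c,\qquad p_0\le1\ \text{ everywhere}.
\end{equation}
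Then \eqref{ez} and \eqref{eb} give
\begin{align*}
p_1'&\le-(n-1+h)p_1+1+\theta^2(1+h)+C\varrho_0,\\
p_2'&\le-(n-2+2h)p_2+|F_\theta|p_1+\theta|F_K|+C\varrho_0\theta^2 .
\end{align*}
At the center $p_2\le2$, since $\tilde\beta/r=\tilde\alpha/r$ there. For $r\le r_c$ the source in the inequality for $p_2$ is $O(\hat r^2)$. For $r\ge r_c$ the coefficient $n-2+2h$ has a positive lower bound independent of $A$, by \eqref{core} and \eqref{coeffout}. So $p_1$ and $p_2$ are bounded independently of $A$. In view of \eqref{sandwich}, this improves the second assumption in \eqref{boot}.

For $r\ge1/A$ we have $n=4$, and \eqref{coeffout} gives
\[
p_1'\le-3.4\,p_1+3.3,\qquad p_2'\le-2.9\,p_2+3.45\max\{p_1,1\}.
\]
If $A$ is large, it follows that $p_1\le1$ for $r\ge A^{-1/2}$, and that $p_2\le1.2$ at the surface. There \eqref{bdry} gives
\[
\tilde\alpha=\tilde\beta+(\theta^2-2h)(\tilde\theta-\tilde\zeta)+O(\tau^2),
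\]
and $\theta^2-2h$ is close to $\frac12$. Hence $|\tilde\alpha|\le3N<nN$ on the surface.

\textbf{Step 4: integration along ingoing rays.} Let $p_3=|\tilde\alpha|/(nN)\le1$. Since $\gamma\lambda=\frac{10}3$, we have $E_-\log(nN)=\frac{10}3a-(n-1)-n'/n$. So \eqref{ea} gives
\[
E_-p_3\le-\Lambda_1p_3+\Lambda_2+C\varrho_0\theta,\qquad
\Lambda_1=\tfrac{20}3\theta+2-n-2h-\frac{n'}n,\qquad \Lambda_2=\frac{|F_\theta|+p_0\theta|F_K|}n .
\]
For $r\le Ar_c$, \eqref{coeffcore} and \eqref{p0} give $\Lambda_1-\Lambda_2\ge\theta/20$. For $r\ge Ar_c$, \eqref{coeffout} gives
\[
\Lambda_1-\Lambda_2\ge6.6-0.02-1-(n+3.4/n)\ge0.7 .
\]
Thus $E_-(1-p_3)\ge-\Lambda_1(1-p_3)$ for small $\varrho_0$. Every ingoing ray in $\calR$ starts on $C_{u_0}$ or on the surface, and $p_3<1$ at both. Also $\Lambda_1=O(\hat r)$ is integrable along the ray up to the center. So $p_3<1$ on $\calR$, including the center. This closes the bootstrap, and \eqref{error} follows from $w\le C\theta\omega^{5/4}$.
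\end{proof}

\section{Nonlinear collapse}\label{sec6}
In this section $\theta,\zeta,h,q$ belong to the nonlinear solution. We compare it with the singular steady state by means of $\Gamma$, $G$ and
\[
D=\mu-\mu_\infty(r),\qquad Z=z+\tfrac12D,\qquad \Pi=3-G-\zeta/\sqrt z .
\]
Note that $1-\mu=\frac1{2z}-D$, $\mu-r^2=\frac1z-\frac12+D$ and $\Gamma=\frac12+D-\Sigma$. By \eqref{first},
\begin{equation}\label{D}
D'=(1-\mu)\theta^2-\tfrac12-D,\qquad E_-D=\tfrac12+D-(1-\mu)\zeta^2 .
\end{equation}
The inequalities we propagate are
\begin{equation}\label{cone}
D>0,\qquad\Gamma>0,\qquad G>0,\qquad\zeta^2<Z<\theta^2,\qquad\Pi>0 .
\end{equation}
The next proposition does not assume that the solution is close to a steady state.

\begin{proposition}\label{collapse}
For every $R_1\in(2M_\infty,R_\infty)$ there are $T>0$ and $\epsilon_1>0$ with the following property. Consider a smooth solution for $u\le u_1$ with $|M-M_\infty|\le\epsilon_1$ and $R(u_1)\le R_1$. Suppose it is also given for $u_1\le u\le u_1+T$ inside an ingoing ray $\calN$, which starts at an interior point of $C_{u_1}$ and stays in $r>0$. Assume that:
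\begin{enumerate}
\item[(i)] on $\calN$, and on the part of $C_{u_1}$ between $\calN$ and the surface, we have $\mu<1$, $a\le3$ and \eqref{cone}, and $\sigma>1$ except at the surface;
\item[(ii)] $\zeta\ge1$ where $C_{u_1}$ meets the surface.
\end{enumerate}
Then $u_*<u_1+T$, and $R$ decreases strictly to $0$ on $[u_1,u_*)$. In the region $\calD$ between $\calN$ and the surface we have $E_-\sigma>0$, and $\sigma>1$ away from the surface. On each outgoing ray in $\calD$, the set $\{\mu\ge1\}$ is empty or is a final segment.
\end{proposition}

It is essential that $T$ does not depend on $\calN$.

\begin{proof}
Outgoing rays in $\calD$ start on $\calN$. Ingoing rays in $\calD$ start on $C_{u_1}$ or on the surface.

\textbf{Step 1: the surface.} On the surface, $\Gamma$, $q$ and $Z$ are functions of $R$ and $M$. For $M=M_\infty$ and $R=xR_\infty$,
\[
\Gamma=\frac23\Big(\frac1x-x^2\Big),\qquad\frac1q=\frac{2(3x-2)}{3x^3},\qquad Z=\frac3{3-x^2}+\frac1{3x}-\frac14-\frac{x^2}{12}.
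\]
For $x<1$ we have $\Gamma>0$ and $1/q<\frac23$. The function $Z$ is convex, equals $\frac32$ at $x=1$, and is less than $\frac32$ at $x=\frac23$. By continuity there are $\epsilon_1>0$ and $c\in(0,1)$, depending only on $R_1$, such that on the surface
\begin{equation}\label{surf}
\Gamma>0\ \text{ if }R\le R_1,\qquad Z/q\le1-c\ \text{ if }2M<R\le R_1 .
\end{equation}

\textbf{Step 2: propagation of the inequalities.} Suppose that on $\calD\cap\{u\le u'\}$ the solution is smooth and
\begin{equation}\label{boot2}
R\le R_1,\qquad\Gamma\ge0,\qquad\sigma\ge1,\qquad\max\{b,0\}^2Z\le1 .
\end{equation}
The last condition says that $\theta^2\ge Z$ where $\mu<1$. We improve all four conditions.

Since $r$ decreases along ingoing rays, $r\le R_1$, and so $1\le z\le\frac32$. Where $\mu\ge1$ we have $b\le0$ and $L\mu\ge\eta>0$. Hence $\{\mu\ge1\}$ is empty or a final segment of each outgoing ray.

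(a) By \eqref{GG}, $LG+BG=3\Gamma/\eta\ge0$, where $B=(h+d-1)b=(\mu-r^2)/\eta+1/\zeta-b$ is regular. Thus $G>0$. Then $E_-\Gamma\ge\Gamma$, and \eqref{surf} gives $\Gamma>0$.

(b) On an outgoing ray, as long as $D\ge0$ and $\mu<1$, we have $\theta^2\ge z$. Then \eqref{D} gives $D'\ge-(1+z)D$. Thus $D>0$ where $\mu<1$, and this is obvious where $\mu\ge1$.

(c) We show that $\zeta^2<Z$ where $\mu\le1$. At a first point of an outgoing ray with $\zeta^2=Z$, we use $\eta L=(1-\mu)E_+$, \eqref{first} and \eqref{D} to get
\[
\eta L(\zeta^2-Z)=2\Sigma-\frac{\Sigma^2}{2Z}-\Big(\frac2z-1+2D\Big)Z+\Big(\frac1{2z}-D\Big)\Big(\frac14+\frac D2-2z(z-1)\Big).
\]
The right side is increasing in $\Sigma$ for $\Sigma\le2Z$, and $\Sigma\le\frac12+D\le1$ by (a). We therefore replace $\Sigma$ by $\frac12+D$. By convexity in $D$,
\[
\frac{(\frac12+D)^2}{z+\frac12D}\ge\frac1{4z}+\Big(\frac1z-\frac1{8z^2}\Big)D .
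\]
The terms without $D$ cancel, and the terms with $D^2$ are negative. What remains is
\[
\eta L(\zeta^2-Z)\le\Big(2(z-1)^2+\frac14-\frac5{4z}+\frac1{16z^2}\Big)D\le\Big(\frac12+\frac14-\frac56+\frac1{16}\Big)D<0 .
\]
This is impossible at a first point of contact.

(d) On the surface, if $\mu<1$ then $b\zeta=\zeta^2/q\le1-c$ and $\theta^2=q^2/\zeta^2>Z$, by (c) and \eqref{surf}. If $\mu\ge1$ then $b\zeta\le0$. In both cases
\begin{equation}\label{Rdot}
a\,\frac{d}{du}\log R=U\log r=b\zeta-1\le-c .
\end{equation}

(e) We show that $\max\{b,0\}^2Z<1$. This holds where ingoing rays start, by (i) and (d). At a first point of an ingoing ray where it fails, $\mu<1$ and $\zeta^2<\theta^2=Z$. There
\[
E_-(\theta^2-Z)=2hZ-2\theta\zeta+2z(z-1)-\tfrac12\big(\tfrac12+D-(1-\mu)\zeta^2\big).
\]
The right side is decreasing in $\zeta$ for $\zeta\le\theta$, so we may replace $\zeta$ by $\sqrt Z$. Also
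\begin{equation}\label{dh}
h-(2-z)=\frac{2z(1-r^2)}{1-\mu}\,D\ge2D .
\end{equation}
We obtain
\[
E_-(\theta^2-Z)\ge2(h-2+z)Z-\Big(z-\frac12-\frac1{8z}+\frac Z2\Big)D\ge\frac52ZD>0,
\]
which is again impossible.

(f) Let $f=\zeta/\sqrt z$. From \eqref{GG} and $f'=(d-h-z+1)f$ we get, where $\mu<1$,
\[
\Pi'+(h+d-1)\Pi=(d-1)(3-2f)+3\theta\zeta-2q-(2-z)f .
\]
Here $d\ge1$ and $f^2\le Z/z\le\frac54$. Since $\sigma\ge1$, we have $3\theta\zeta-2q\ge\theta\zeta\ge zf\ge(2-z)f$. Hence $L\Pi+B\Pi\ge0$, and $\Pi>0$ where $\mu\le1$. Where $\mu\ge1$, \eqref{GG} gives
\[
L(3-G)+B(3-G)=3(1/\zeta-b)+3\zeta-2\zeta/\sigma^2>0 .
\]
So $G<3$ everywhere. Now $b\zeta\le f$ where $\mu\le1$, and $b\zeta\le0$ elsewhere. We conclude that
\[
E_-\log\sigma^2=3-G-b\zeta>0,
\]
and therefore $\sigma>1$ away from the surface.

The strict inequalities $dR/du<0$, $\Gamma>0$, $E_-\sigma>0$ and $\max\{b,0\}^2Z<1$ persist slightly beyond $u'$, and they imply \eqref{boot2} there. By continuity, (a)--(f) hold as long as the solution exists and $u\le u_1+T$.

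\textbf{Step 3: continuation.} We first show that
\begin{equation}\label{upper}
\zeta^2\le2,\qquad a\le4\qquad\text{in }\calD .
\end{equation}
Where $\mu<1$ we have $\zeta^2<Z\le\frac74$, and $(\log(a/\sqrt z))'=2-z-h<0$ by \eqref{dh}. Where $\mu\ge1$ we have $La<0$. There also $\Sigma\le\mu\le2(\mu-r^2)$, so $L\zeta=1-(\mu-r^2)\zeta^2/\Sigma\le1-\frac12\zeta^2$. This proves \eqref{upper}.

Suppose that $u_*\le u_1+T$ and that $R$ does not tend to zero. On an outgoing ray, $r$ attains its minimum at an endpoint. So $r$ has a positive lower bound in $\calD$. By \eqref{upper}, $E_-\mu=\mu-r^2-(1-\mu)\zeta^2\le3\mu$. Thus $r^3\mu$ does not increase along ingoing rays, and $\mu$ is bounded. The inequality $L\zeta\ge1-\mu\zeta^2/r^2$ bounds $\zeta$ from below. Then $r^2\le\eta\zeta\le\mu$ bounds $\eta$ from both sides. We have $L(r\mu)\ge r\eta$ where $\mu\le1$, and $L\mu\ge\eta$ elsewhere. So the outgoing rays have bounded length in the parameter of $L$, and $\log a$ is bounded by \eqref{reg}. Proposition \ref{local} now extends the solution, a contradiction. Hence, before time $u_1+T$, the solution can only end with $R\to0$.

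\textbf{Step 4: the time of collapse.} Below, $T_1,c_1,c_2>0$ depend only on $R_1$. By \eqref{Rdot} and \eqref{upper}, $R$ reaches the value $M$ before some time $u_1+T_1$. On the surface, while $R\ge M$,
\[
U\log\zeta=(1-G-\zeta^2)+L\zeta=2-G-\mu\zeta^2/R^2\ge-1-4/M^2 .
\]
With \eqref{Rdot} and (ii), this gives $\zeta\ge c_1$ on that part of the surface.

Let $\bar r(u)$ and $\bar a(u)$ be the values of $r$ and $a$ on the ingoing ray which leaves the surface at $R=2M$. By \eqref{reg}, $L\log(r^2/a)=(1-r^2)/\eta>0$. So $R^2/a\ge\bar r^2/\bar a$, where $a$ is taken on the surface. For $R\le2M$,
\[
\frac{d\bar r^2}{du}=-\frac{2\bar r^2}{\bar a},\qquad\frac{dR^2}{du}=-2(1+|b|\zeta)\frac{R^2}a,\qquad |b|\zeta=\Big(\frac{2M}R-1\Big)\frac{\zeta^2}{R^2}.
\]
It follows that
\[
\frac d{du}(\bar r^2-R^2)\ge-\frac{|b|\zeta}{1+|b|\zeta}\,\frac{dR^2}{du}\ge0 .
\]
Integrating over $M\le R\le2M$, we find $\bar r^2\ge\bar r^2-R^2\ge c_2$ once $R\le M$. From then on,
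\[
\frac{dR^2}{du}\le-\frac{2\bar r^2}{\bar a}\le-\frac{c_2}2 .
\]
Since $M<1$, the proposition holds with $T=T_1+2/c_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Phi$ be one of the five quantities $D$, $\Gamma$, $G$, $Z-\zeta^2$, $\theta^2-Z$. Each is a smooth function of $(r,K,\theta,\zeta,\beta)$ which vanishes on the singular steady state. Evaluate its differential there on the mode \eqref{mode}, with the coefficients \eqref{sing} and $\calV=5-2z$. Writing $\vartheta=\sqrt z$, the five results are $\omega$ times, in order,
\begin{gather*}
\frac1\vartheta,\qquad\vartheta-\psi,\qquad2\vartheta\big[(\lambda+\vartheta)(\lambda-\psi)+\vartheta^2-4\big],\\
\frac1{2\vartheta}+2\vartheta\big(\vartheta(\lambda-\psi)-1\big),\qquad2\vartheta\big(1+\vartheta(\lambda+\psi)\big)-\frac1{2\vartheta}.
\end{gather*}
All five numbers exceed $0.8$ when $\lambda\ge1.7$, $-\frac32\le\psi\le0$ and $1\le\vartheta^2\le\frac32$.

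Let $\varrho\le\varrho_0$, and consider a region as in Proposition \ref{apriori} on which \eqref{small} holds with $\varrho$ in place of $\varrho_0$. Restrict to points where $r$ and $\tau$ have fixed positive lower bounds. By Lemma \ref{omega}(1), $\tau\omega$ is then bounded below uniformly in $\kappa$. So Lemmas \ref{steady} and \ref{omega}(3), together with \eqref{ellformula} and \eqref{error}, give
\begin{equation}\label{expand}
\Phi\ge\tau\omega\,\big(0.8-C\varrho-o(1)\big),\qquad |\Pi-2|+|a-2\vartheta|+|\zeta-\vartheta|\le C\varrho+o(1).
\end{equation}
Here $o(1)$ is as small as we wish if we first take $\kappa$ large and then $\delta$ small. The constant $C$ does not depend on the lower bounds for $r$ and $\tau$.

On the whole region, $\mu<1$ and $\sigma^2=\sigma_\kappa^2(1+O(\varrho))$. For $r\le\frac12$ we have $\sigma_\kappa^2\ge2-o(1)$. For $r\ge\frac12$, \eqref{sigma} gives $(\log\sigma^2)'=-2+O(\varrho)+o(1)$. So, for small $\varrho$, statement (1) of the theorem holds on this region. For $u\le u_0$ it holds by smooth dependence on $\delta$.

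We now choose the constants, in the following order.
\begin{enumerate}
\item Fix $\varrho$ so small that the preceding paragraph applies and $C\varrho\le0.1$ in \eqref{expand}.
\item Fix a small $\varepsilon\in(0,\varrho]$ with $(\varepsilon+\varepsilon^{1/30})\sup\omega^{1/4}\le\varrho$ for all large $\kappa$.
\item Define $R_1<R_\infty$ by $2M_\infty/R_1-\mu_\infty(R_1)=\varepsilon/8$, and take $T,\epsilon_1$ from Proposition \ref{collapse}.
\item Using Lemma \ref{omega}(1), fix $r_0<\frac12$ such that $(\tau+\tau^{1/30})\omega^{1/4}\le\varrho$ whenever $r\le r_0$, $\tau\le\varepsilon e^{2T}$ and $\kappa$ is large.
\item Take $\kappa$ large, and finally $\delta$ small.
\end{enumerate}

Define $u_1$ by $\tau(u_1)=\varepsilon$, and let $\calN$ be the ingoing ray from the point $r=r_0$ of $C_{u_1}$. Propositions \ref{local} and \ref{apriori} show that the solution exists for $u\le u_1$, and inside $\calN$ for $u\le u_1+T$. Indeed, along $\calN$ we have $d\log r/du=-1/a\ge-1$, so $r\ge r_0e^{-T}$ there. Hence \eqref{expand} applies on $\calN$ and on the outer part of $C_{u_1}$. This gives hypotheses (i) and (ii) of Proposition \ref{collapse}. It also gives $D\ge\varepsilon/4$ where $C_{u_1}$ meets the surface. Since $M=M_\infty+o(1)$, this implies $R(u_1)\le R_1$.

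Proposition \ref{collapse} now gives (1) and (4), and shows that $R$ decreases strictly to $0$. Let $u_H$ be the time at which $R=2M$. Since $\mu=2M/R$ on the surface, and $\mu$ increases along outgoing rays wherever $\mu\ge1$, the statements on trapped spheres in (2) follow.

The surface is also a timelike curve in the Schwarzschild spacetime of mass $M$. It starts in the exterior and crosses $r=2M$ with decreasing radius, so it enters the black hole region. There it reaches $r=0$ in proper time at most $\pi M$. The vacuum region outside this curve has a complete future null infinity. The cone $C_u$ reaches it exactly when $R(u)>2M$, that is, when $u<u_H$. This proves (2) and (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{kick}]
The slice $t=0$ has tangent vector $\frac12(E_+-E_-)=r\partial_r$, and the three-velocity of the fluid is $\mathsf v=(\zeta-\theta)/(\zeta+\theta)$. The data are therefore
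\[
K=K_\kappa,\qquad\theta=\frac{1-\mathsf v}{\sqrt{1+\mathsf v^2}}\,\theta_\kappa,\qquad\zeta=\frac{1+\mathsf v}{\sqrt{1+\mathsf v^2}}\,\theta_\kappa .
\]
By \eqref{first}, the only constraint on these variables is $r\partial_rK=\frac12(\theta^2+\zeta^2)-h$, and it holds.

The data are static near the center and near the surface. For small $\bar u$, the part of $\{t\ge0,\ u\le\bar u\}$ which can be influenced by the support of $\chi$ stays away from the center. On that part we solve the semilinear system \eqref{reg}, as in Proposition \ref{local}. All compatibility conditions hold at the surface. This gives a perturbation $\calS_\delta$.

At $t=0$ we have $W=0$, and hence $W_{tt}=0$. Also $\dot\theta-\dot\zeta=2\theta_\kappa\chi$, so $W_t=r\chi$ by \eqref{lin}. Then \eqref{ellformula} gives
\[
\ell=\frac{\int r\chi W_*\,dy}{2\lambda\int W_*^2\,dy}>0,
\]
and Theorem \ref{main} applies.
\end{proof}

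\end{document}
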